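\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{Self-similar blow-up for the critical thin film equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study singularities of the mass-critical unstable thin film equation with linear mobility in $\R^N$, $N\le 3$. We prove that every weak solution with negative energy and less than twice the critical mass blows up at the self-similar rate, concentrates mass at exactly one point, and approaches the set of compactly supported self-similar profiles in the energy norm. Close to the critical mass there is only one profile of each mass, and the solution converges to one of them. In particular, this family of self-similar solutions is nonlinearly stable in the energy space. We assume neither symmetry nor regularity of the free boundary. The main step is a monotonicity formula for the energy, measured on a length scale that is defined by a Morrey norm. It is proved by separating the collapsing droplet from the surrounding film along the level sets of the pressure.
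\end{abstract}

\section{Introduction}

\subsection{Motivation}

When a diffusion competes with a focusing mechanism, one first asks whether singularities form, and then how fast and in which shape they do so. A basic fourth-order model for such a competition is the long-wave unstable thin film equation
\begin{equation}\label{tfe}
\partial_t h+\dv\big(h\nabla(\Delta h+h^p)\big)=0
\end{equation}
in $\R^N$. Here $h\ge0$ is the height of a viscous film that is stabilized by surface tension and destabilized by a second force. The equation also serves as a local model for aggregation, see \cite{BP98,CEFF}. It conserves the mass and dissipates the energy,
\[
M(h)=\int h,\qquad E(h)=\int e(h),\qquad e(h)=\frac12|\nabla h|^2-\frac{h^{p+1}}{p+1}.
\]

The behavior of solutions depends on $p$. For $p<1+\frac2N$ solutions exist globally \cite{BP98,CEFF}, and for larger exponents they may blow up \cite{BP00,Bian}. We consider the critical case in the physical dimensions,
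\[
p=1+\frac2N,\qquad N\in\{1,2,3\},
\]
in which \eqref{tfe} is invariant under $h\mapsto\rho^{-N}h(t/\rho^{N+4},x/\rho)$. This scaling preserves the mass, and there is a critical mass $M_c$, identified by Witelski, Bernoff and Bertozzi \cite{WBB} for $N=1$ and by Liu and Wang \cite{LW} in general. Below $M_c$ there are global solutions \cite{WBB,CEFF}. Above $M_c$ the energy can be negative, and then the second moment forces blow-up in finite time, as shown by Bertozzi and Pugh \cite{BP00} for $N=1$ and in \cite{LW} in higher dimensions.

The second moment argument does not describe the singularity. The computations and formal asymptotics in \cite{WBB} suggest that it is self-similar. Slep\v cev and Pugh \cite{SP} constructed compactly supported self-similar blow-up solutions in one dimension, see also Evans, Galaktionov and King \cite{EGK}. Slep\v cev \cite{Slepcev} proved that those with a single maximum are linearly stable and that the others are linearly unstable. We are not aware of a published proof that nearby solutions of the nonlinear equation blow up in the same way, or of an upper bound for the blow-up rate, even for $N=1$.

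In this paper, we show that self-similar blow-up is the only possibility for solutions with negative energy and mass less than $2M_c$. Near the critical mass we identify the limiting profile and prove its stability. The latter is a counterpart of the universality theorem of Merle and Rapha\"el \cite{MR} for the mass-critical Schr\"odinger equation, where, however, the blow-up rate has a logarithmic correction.

The difficulty is the part of the film that does not collapse. Formally, $\frac{d}{dt}\int|x|^2h=2(N+2)E$, and the Cauchy--Schwarz inequality shows that $|E|\,(\int|x|^2h)^{(N+2)/2}$ increases if $E<0$, much like the quotient of Berryman and Holland \cite{BH} for fast diffusion. If all of the mass collapsed, this would give the rate. In general some mass stays behind, and the moment has to be truncated. The truncation error is quadratic in the height of the surrounding film, whereas the rescaled energy may be arbitrarily small. One has to rule out that the droplet sheds its excess mass and collapses ever more slowly along the family of steady states. We do this by cutting where the \emph{pressure} $\Delta h+h^p$ drops from its value in the droplet to its value in the film. Every error made by such a cut is controlled by the excess dissipation.

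Our setting differs from that of the stability theory for \emph{spreading} droplets in \cite{Seis,SW,GI}. There the free boundary is fixed by a change of variables, which gives regularity and rates of convergence for perturbations that vanish at the contact line like the profile does. The perturbations considered here may be positive everywhere or have disconnected support. We need only the nondegeneracy of the linearized operator, and in return we obtain no rate of convergence to the profile.

\subsection{Rate, profile and stability of the blow-up}

The critical mass comes from the sharp Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\frac1{p+1}\int v^{p+1}\le\frac12\left(\frac{M(v)}{M_c}\right)^{2/N}\int|\nabla v|^2,\qquad 0\le v\in L^1\cap H^1 .
\end{equation}
We use the following result of Liu and Wang \cite{LW}. Up to multiples and dilations, \eqref{GN} has a unique radially nonincreasing optimizer $Q$. It is supported in a ball $\overline{B_R}$ and satisfies
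\begin{equation}\label{Q}
\Delta Q+Q^p=1\ \text{ in }B_R,\qquad Q(R)=Q'(R)=0,\qquad Q'<0\ \text{ on }(0,R),
\end{equation}
and $M_c=M(Q)$. By the equality case in the P\'olya--Szeg\H o inequality \cite{BZ}, every optimizer is a translate of a radially nonincreasing one. In what follows, a \emph{dilate} of $v$ is a function $\rho^{-N}v(\cdot/\rho)$.

We work with weak solutions that have zero contact angle and satisfy the energy inequality, see Definition \ref{def}. A solution on $[0,T)$ is \emph{maximal} if $T=\infty$ or $\limsup_{t\uparrow T}\|\nabla h(t)\|_{L^2}=\infty$. Maximal solutions exist for all nonnegative data in $L^1\cap H^1$ with finite second moment (Theorem \ref{Texist}). Our results hold for every maximal solution, so uniqueness is not needed.

The first result is the blow-up rate.

\begin{theorem}[Blow-up rate]\label{Trate}
Let $h$ be a maximal weak solution of \eqref{tfe} whose initial datum satisfies
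\begin{equation}\label{hyp}
E(h_0)<0\quad\text{and}\quad M(h_0)<2M_c .
\end{equation}
Then $T<\infty$, and there is a constant $C$, depending on $h_0$, such that
\[
C^{-1}(T-t)^{-\frac{N+2}{N+4}}\le\int|\nabla h(t)|^2\le C(T-t)^{-\frac{N+2}{N+4}}\quad\text{for all }t\in[0,T).
\]
\end{theorem}

This is the rate of the self-similar solutions. To describe them, we set
\[
a=\frac1{N+4},\qquad\lambda(t)=(T-t)^a .
\]
A \emph{profile} is a nonzero, nonnegative, compactly supported function $V\in H^1$ with $\Delta V\in L^\infty$ such that $\Delta V+V^p+\frac a2|y|^2$ is locally constant on $\{V>0\}$. Every profile gives a solution $\lambda^{-N}V((x-x_T)/\lambda)$ of \eqref{tfe}.

\begin{theorem}[Asymptotic self-similarity]\label{Tself}
Under the hypotheses of Theorem \ref{Trate}, there are a point $x_T\in\R^N$, a mass $M_*\in(M_c,M(h_0)]$ and a measure $\mu_*$ without atoms such that
\[
h(t)\rightharpoonup M_*\delta_{x_T}+\mu_*\quad\text{as }t\uparrow T
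\]
in the sense of measures. Moreover,
\[
\lim_{t\uparrow T}\ \inf_V\ \big\|\nabla_y\big(\lambda^Nh(t,x_T+\lambda y)-V(y)\big)\big\|_{L^2(\R^N)}=0,
\]
where the infimum is taken over all profiles of mass $M_*$.
\end{theorem}

The bound $2M_c$ is optimal for concentration at a single point. Indeed, by the next theorem there are profiles with mass arbitrarily close to $M_c$, and two self-similar solutions with disjoint supports can be added.

Near the critical mass, the infimum can be removed.

\begin{theorem}[Universality and stability]\label{Tstab}
There exists $\delta>0$ with the following properties.
\begin{enumerate}
\item For each $m\in(M_c,M_c+\delta)$ there is exactly one profile $V_m$ of mass $m$. It is radially symmetric and decreasing.
\item If $h$ is a maximal weak solution with $E(h_0)<0$ and $M(h_0)<M_c+\delta$, then
\[
\lim_{t\uparrow T}\big\|\nabla_y\big(\lambda^Nh(t,x_T+\lambda y)-V_{M_*}(y)\big)\big\|_{L^2(\R^N)}=0 .
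\]
\item For all $m\in(M_c,M_c+\delta)$ and $\eps>0$ there is $\eps'>0$ such that, whenever
\[
\|h_0-V_m\|_{L^1}+\|\nabla(h_0-V_m)\|_{L^2}\le\eps',
\]
the second statement applies to every maximal weak solution with datum $h_0$, and $|M_*-m|\le\eps$.
\end{enumerate}
\end{theorem}

Thus, near the critical mass, the linear stability found in \cite{Slepcev} for $N=1$ holds on the nonlinear level, in the energy space, and in dimensions two and three as well.

We do not treat masses $M\ge2M_c$, and we do not decide whether blow-up is possible while the energy stays nonnegative. Away from $M_c$, we do not prove that the solution selects a single profile.

The paper is organized as follows. In Section \ref{S2} we define weak solutions, introduce the two sets of rescaled variables in which we work, and state the results about them. Section \ref{S3} deduces Theorems \ref{Trate}--\ref{Tstab}. The remaining sections prove the statements of Section \ref{S2}. Section \ref{S4} collects estimates at a fixed time, and Section \ref{S5} contains the monotonicity formula. Convergence in similarity variables is shown in Section \ref{S6}, the profiles near the critical mass are classified in Section \ref{S7}, and solutions are constructed in Section \ref{S8}.

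\section{Rescaled variables and main estimates}\label{S2}

We write $\|\cdot\|_q$ for the norm of $L^q(\R^N)$, and $A\sim B$ if $C^{-1}B\le A\le CB$. Recall that functions in $H^2(\R^N)$ are continuous and vanish at infinity, since $N\le3$.

Let $\A$ be the set of nonnegative $v\in L^1\cap H^2$ whose pressure $P=\Delta v+v^p$ belongs to $H^1_\loc(\{v>0\})$ and has finite dissipation,
\[
D(v)=\int v|\xi|^2<\infty,\qquad\xi=\nabla P .
\]
Integrals involving $\xi$ are always taken over $\{v>0\}$. We show in Section \ref{S4} that
\begin{equation}\label{stress}
\int v\,\xi\cdot X=S(v;X)\quad\text{for all }v\in\A,\ X\in C_c^\infty(\R^N;\R^N),
\end{equation}
where
\[
S(v;X)=\int\nabla v\cdot DX\,\nabla v+\Big(\frac12|\nabla v|^2-\frac p{p+1}v^{p+1}\Big)\dv X-\frac12v^2\Delta\dv X .
\]

\begin{definition}\label{def}
A \emph{weak solution} of \eqref{tfe} is a weakly continuous curve $h:[0,T)\to H^1$ of nonnegative functions of constant finite mass with the following properties. For almost every $t$ we have $h(t)\in\A$. For all $\varphi\in C_c^\infty$ and $s<t$,
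\begin{equation}\label{weak}
\int\varphi h(t)-\int\varphi h(s)=\int_s^t\!\int h\,\xi\cdot\nabla\varphi .
\end{equation}
There is a set $\T\subset[0,T)$ of full measure, with $0\in\T$, such that
\begin{equation}\label{energy}
E(h(t))+\int_s^tD(h)\le E(h(s))\quad\text{for all }s\in\T,\ t\in(s,T).
\end{equation}
\end{definition}

\begin{theorem}[Existence]\label{Texist}
For every nonnegative $h_0\in L^1\cap H^1$ with $\int|x|^2h_0<\infty$ there is a maximal weak solution with $h(0)=h_0$.
\end{theorem}

Our first rescaling is determined by the solution itself. Fix a smooth nonincreasing function $\eta_0$ with $\eta_0=1$ on $[0,1]$ and $\eta_0=0$ on $[2,\infty)$, and define $Y$, $\phi$ and $\chi$ by
\[
Y(y)=\eta_0(|y|)\,y=\nabla\phi(y),\qquad\phi(0)=0,\qquad\chi=\sup\phi-\phi .
\]
Then $\phi=\frac12|y|^2$ in $B_1$, $\chi$ is supported in $\overline{B_2}$, and $|Y|^2\le Y\cdot y$. With an exponent $\gamma\in(0,\frac14]$ that depends only on $N$ and is fixed in Lemma \ref{Lgamma}, we introduce a Morrey norm, a length scale and a scale-invariant energy:
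\begin{equation}\label{Phi}
\Phi(v)=\sup_{r>0,\,z\in\R^N}r^{-\gamma}\int\chi\Big(\frac{x-z}r\Big)v,\qquad\ell(v)=\Phi(v)^{-1/\gamma},\qquad\Nn(v)=-\ell(v)^{N+2}E(v).
\end{equation}
The integral in \eqref{Phi} is at most $C\min\{\|v\|_1,r^{N/2}\|v\|_2\}$. Hence the supremum is attained for nonzero $v\in L^1\cap L^2$, and
\begin{equation}\label{Phicont}
|\Phi(u)-\Phi(v)|\le C\|u-v\|_1^{1-2\gamma/N}\|u-v\|_2^{2\gamma/N}.
\end{equation}
We call $v$ \emph{centered} if the supremum is attained at $(r,z)=(1,0)$. If it is attained at $(r,z)$, then $r^Nv(z+r\,\cdot)$ is centered.

\begin{prop}[The length scale]\label{Pscale}
Let $0\le v\in L^1\cap H^1$ with $M(v)\le2M_c$ and $E(v)<0$. Then $\int|\nabla v|^2\sim\ell(v)^{-N-2}$, and every maximizing radius in \eqref{Phi} satisfies $r\sim\ell(v)$. For each $\eps>0$, some ball of radius $C_\eps\ell(v)$ carries mass at least $M_c-\eps$. The constants do not depend on $v$.
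\end{prop}

Together with \eqref{GN}, this gives
\begin{equation}\label{Nbound}
0<\Nn(v)\le C(M(v)-M_c).
\end{equation}
Our main estimate says that $\Nn$ cannot decrease while it is small.

\begin{theorem}[Monotonicity formula]\label{Tmono}
Let $M_1<2M_c$. There is $\nu>0$ such that every weak solution with $E(h_0)<0$ and $M(h_0)\le M_1$ has the following properties.
\begin{enumerate}
\item The function $t\mapsto\min\{\Nn(h(t)),\nu\}$ is nondecreasing on $\T$.
\item The function $t\mapsto\ell(h(t))^{N+4}$ is Lipschitz on $[0,T)$.
\item There is $c=c(h_0)>0$ such that $D(h(t))\ge c\,\ell(h(t))^{-2N-6}$ for almost every $t$.
\end{enumerate}
\end{theorem}

Once the blow-up time and point are known, we pass to the similarity variables
\begin{equation}\label{simvar}
\tau=-\log(T-t),\qquad v(\tau,y)=\lambda^Nh(t,x_T+\lambda y).
\end{equation}
In these variables \eqref{tfe} reads $\partial_\tau v+\dv(v(\xi+ay))=0$, and profiles are stationary.

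\begin{theorem}[Convergence in similarity variables]\label{Tconv}
Let $h$ be a weak solution on $[0,T)$, $T<\infty$, with mass $M<2M_c$, and let $v$ be given by \eqref{simvar}. Suppose that $\|\nabla v(\tau)\|_2$ is bounded and that, for some $M_*\ge M_c$,
\begin{equation}\label{tight}
\limsup_{\tau\uparrow\infty}\Big|\int\varphi(y/K)\,v(\tau,y)\,dy-M_*\varphi(0)\Big|\le C_\varphi K^{-2}\quad\text{for all }\varphi\in C_c^\infty,\ K\ge1 .
\end{equation}
Then $M_*>M_c$, and every sequence $\tau_n\uparrow\infty$ has a subsequence along which $\nabla v(\tau_n)\to\nabla V$ in $L^2(\R^N)$ for a profile $V$ of mass $M_*$.
\end{theorem}

The last ingredient is the classification of profiles.

\begin{theorem}[Profiles near the critical mass]\label{Tprof}
There is $\delta>0$ such that for each $m\in(M_c,M_c+\delta)$ there is exactly one profile $V_m$ of mass $m$. It is radially decreasing, has negative energy, and depends continuously on $m$ in $L^1\cap H^1$.
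\end{theorem}

\section{Blow-up asymptotics for the film height}\label{S3}

In this section we derive the theorems of the introduction from those of Section \ref{S2}.

\begin{proof}[Proof of Theorem \ref{Trate}]
Write $\ell=\ell(h(t))$ and $u=-E(h(t))$. By \eqref{Nbound} and the first part of Theorem \ref{Tmono}, we have $u\sim\ell^{-N-2}$ on $\T$. By \eqref{energy} and the third part, $u$ is nondecreasing on $\T$ and $u'\ge c\,u^{(2N+6)/(N+2)}$ almost everywhere. Integration gives
\[
u(s)^{-\frac{N+4}{N+2}}\ge c(t-s)\quad\text{for all }s\in\T,\ s<t<T.
\]
Hence $T<\infty$ and $\ell^{N+4}\ge c(T-t)$, first on $\T$ and then everywhere by continuity. Since $h$ is maximal, $\liminf_{t\uparrow T}\ell=0$, and the Lipschitz bound gives $\ell^{N+4}\le C(T-t)$. Proposition \ref{Pscale} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tself}]
By Theorem \ref{Trate}, \eqref{GN} and Nash's inequality,
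\[
\int|\nabla h|^2+h^{p+1}\le C\lambda^{-N-2},\qquad\int h^2\le C\lambda^{-N}.
\]
For $\varphi\in C_c^\infty$, $x_0\in\R^N$ and $\rho\ge\lambda(t)$, the identities \eqref{weak} and \eqref{stress} therefore give
\[
\Big|\frac d{dt}\int\varphi\Big(\frac{x-x_0}\rho\Big)h\Big|\le C_\varphi\rho^{-2}\lambda^{-N-2}.
\]
Because $\int_t^T\lambda^{-N-2}=C\lambda(t)^2$, the solution has a limit measure $\mu$ as $t\uparrow T$, and
\begin{equation}\label{final}
\Big|\int\varphi\Big(\frac{x-x_0}{K\lambda(t)}\Big)\big(h(t)\,dx-d\mu\big)\Big|\le C_\varphi K^{-2}\quad\text{for all }K\ge1 .
\end{equation}
Letting $K\uparrow\infty$ shows that $\mu$ has total mass $M(h_0)$.

Let $\eps>0$. By Proposition \ref{Pscale} and \eqref{final}, if $K$ is large, then for every $t$ some ball of radius $2K\lambda(t)$ has $\mu$-measure at least $M_c-2\eps$. Thus $\mu$ has an atom of at least this mass. It follows that the largest atom $M_*\delta_{x_T}$ of $\mu$ satisfies $M_*\ge M_c$. Now \eqref{final} with $x_0=x_T$ yields \eqref{tight}, and Theorem \ref{Tconv} gives $M_*>M_c$ and the convergence to the set of profiles.

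Finally, let $x_0\ne x_T$. By the convergence just proved, the gradient of $\lambda^Nh(t,x_0+\lambda\,\cdot)$ tends to zero in $L^2_\loc$. Since the mass is bounded, the function itself tends to zero in $L^1_\loc$. Then \eqref{final} gives $\mu(\{x_0\})\le CK^{-2}$ for every $K$, so $\mu$ has no further atom.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tstab}]
The first two statements follow from Theorems \ref{Tprof} and \ref{Tself}. For the third, set $n(m)=\Nn(V_m)$. This function is continuous and positive, and it tends to zero as $m\downarrow M_c$ by \eqref{Nbound}. We take $M_1=\frac32M_c$ in Theorem \ref{Tmono} and decrease $\delta$ so that \eqref{Nbound} implies $\Nn<\nu$. Then $\Nn(h(t))$ is nondecreasing on $\T$ for every solution as in the second statement. By \eqref{Phicont}, Nash's inequality and \eqref{GN}, it converges to $n(M_*)$. Hence
\begin{equation}\label{sandwich}
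\Nn(h_0)\le n(M_*),\qquad M_*\le M(h_0).
\end{equation}

We claim that $n$ is strictly increasing if $\delta$ is small. Let $M_c<m'<m<M_c+\delta$, and write $E(V_{m'})=A-B$ with $A=\frac12\int|\nabla V_{m'}|^2$. For $1\le\kappa\le m/m'$,
\[
\Nn(\kappa V_{m'})=\kappa^{2-\frac{N+2}\gamma}\,\ell(V_{m'})^{N+2}\,(\kappa^{2/N}B-A),
\]
and $0<\kappa^{2/N}B-A\le C\delta A$ by \eqref{GN}. The logarithmic derivative with respect to $\log\kappa$ is thus at least $c/\delta-(N+2)/\gamma$, which is positive for small $\delta$. We apply \eqref{sandwich} to a maximal solution with datum $\frac m{m'}V_{m'}$, which exists by Theorem \ref{Texist}, and find $M_*\le m$ with $n(m')<n(M_*)$. So the maximum of $n$ over $(M_c,m]$ is attained only at $m$, which proves the claim.

If $h_0$ tends to $V_m$ in $L^1\cap H^1$, then eventually $E(h_0)<0$, while $M(h_0)\to m$ and $\Nn(h_0)\to n(m)$. Now \eqref{sandwich} forces $M_*\to m$.
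\end{proof}

\section{Functions with finite dissipation}\label{S4}

The estimates of this section do not involve time. We first justify integrations by parts on the positivity set, then derive compactness from a bound on the dissipation, and finally describe the possible limits.

\subsection{Integration by parts and compactness}

\begin{lemma}\label{Libp}
Let $0\le v\in H^1$ be continuous and vanish at infinity, and let $\Omega$ be a union of components of $\{v>0\}$. If $F\in W^{1,1}_\loc(\Omega;\R^N)$ is such that $\dv F$ and $|F||\nabla v|/v$ are integrable over $\Omega$, then $\int_\Omega\dv F=0$.
\end{lemma}

\begin{proof}
The function $\min\{1,(v/\eps-1)_+\}$ has compact support in $\Omega$. Its gradient is bounded by $2|\nabla v|/v$ and vanishes where $v>2\eps$. Test with it and let $\eps\downarrow0$.
\end{proof}

For $0\le v\in H^2$, integration by parts in $\R^N$ gives $S(v;X)=-\int P\dv(vX)$. Lemma \ref{Libp} with $F=vPX$ thus proves \eqref{stress}. Conversely, if $0\le v\in L^1\cap H^2$, then
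\begin{equation}\label{converse}
S(v;X)^2\le\Lambda\int v|X|^2\ \text{ for all }X\in C_c^\infty\quad\Longrightarrow\quad v\in\A,\ D(v)\le\Lambda .
\end{equation}
Indeed, Riesz' theorem gives $\xi\in L^2(v\,dy)$ with $-\int P\dv(vX)=\int v\xi\cdot X$. By approximation we may take $X=Z/v$ with $Z\in C_c^\infty(\{v>0\})$, which shows that $\xi=\nabla P$.

We shall also use the Pohozaev field
\[
W=\Big(v\Delta v+\frac12|\nabla v|^2+\frac p{p+1}v^{p+1}\Big)y-(y\cdot\nabla v+Nv)\nabla v .
\]
Since $Np=N+2$, a direct computation gives
\begin{equation}\label{poho}
\dv W=v\,\xi\cdot y-(N+2)e(v)\quad\text{in }\{v>0\}.
\end{equation}

The next inequality is a version with the Hardy--Littlewood maximal function $\M$ of the Glaeser-type estimates in \cite{LN,LV}.

\begin{lemma}\label{Lglaeser}
If $0\le v\in H^2_\loc$ and $\Delta v\in L^2+L^\infty$, then $|\nabla v|^2\le Cv\,\M(\Delta v)$ almost everywhere.
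\end{lemma}

\begin{proof}
Since $\M$ of a mollification is at most the mollification of $\M$, we may assume that $v$ is smooth. Let $H\ge0$ be harmonic in $B_r(x)$ with the boundary values of $v$. Green's representation gives
\[
|(v-H)(x)|+r|\nabla(v-H)(x)|\le Cr\int_{B_r(x)}\frac{|\Delta v(y)|}{|x-y|^{N-1}}\,dy\le Cr^2\M(\Delta v)(x).
\]
Moreover $|\nabla H(x)|\le NH(x)/r$. Thus $|\nabla v(x)|\le C(v(x)/r+r\M(\Delta v)(x))$, and we optimize in $r$.
\end{proof}

The dissipation controls the large values of the pressure. This is in the spirit of the Bernis inequalities, for which we refer to \cite{GGU}.

\begin{lemma}\label{Lpress}
Let $v\in\A$, and let $q$ be smooth and bounded with bounded gradient. Set $\Pi=P+q$ and $D'=\int v|\nabla\Pi|^2$, and let $k\ge\max\{1,2\|v^p+q\|_\infty\}$. Then $f=(|\Pi|-k)_+$ satisfies
\[
|\Delta v|\le2k+f,\qquad\|f\|_2^2\le CkD' .
\]
\end{lemma}

\begin{proof}
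The first bound is clear. On $\{f>0\}$ we have $\sgn(\Pi)\Delta v\ge f+\frac12$. Hence $f\in L^2$, and $f=0$ almost everywhere on $\{v=0\}$. Let $\Psi(\Pi)=\sgn(\Pi)f\min\{f,1\}$. Then $\Psi(\Pi)\Delta v\ge\frac12f^2$ and $|\Psi'(\Pi)|\le2\min\{f,1\}$. By Lemma \ref{Lglaeser}, $|\nabla v|^2/v$ belongs to $L^2$ and is at most $C(k+\M f)$. So Lemma \ref{Libp} applies to $F=\Psi(\Pi)\nabla v$ and gives
\[
\frac12\|f\|_2^2\le2\int\min\{f,1\}|\nabla v||\nabla\Pi|\le C\sqrt{D'}\Big(\int kf^2+f\,\M f\Big)^{1/2}\le C\sqrt{kD'}\,\|f\|_2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{Lcomp}
Let $v_n\in\A$ be bounded in $L^1\cap H^1$, with $D(v_n)$ bounded. Then $v_n$ is bounded in $L^\infty$, and a subsequence converges locally uniformly and in $H^1_\loc$ to a function $V\in L^1\cap H^1$. If in addition $\int v_n|\nabla(P_n+q)|^2\to0$ for some $q$ as in Lemma \ref{Lpress}, then $\Delta V\in L^\infty$ and $\Delta V+V^p+q$ is locally constant on $\{V>0\}$.
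\end{lemma}

\begin{proof}
If $|\Delta v|\le2k+f$, then the interior $H^2$ estimate and Sobolev's embedding on balls of radius $r$ give
\begin{equation}\label{sup}
\|v\|_\infty\le C\big(r^{-N/2}\|v\|_2+r^2k+r^{2-N/2}\|f\|_2\big).
\end{equation}
Let $v=v_n$ and $s=\|v\|_\infty\ge1$. We use Lemma \ref{Lpress} with $q=0$ and $k=2s^p$, and take $r=\kappa s^{-1/N}$ with $\kappa$ small. The middle term in \eqref{sup} is absorbed, and
\[
s\le Cs^{1/2}\|v\|_2+Cs^{1-1/N}D(v)^{1/2}.
\]
So $v_n$ is bounded in $L^\infty$, and by Lemma \ref{Lpress} in $H^2_\loc$. This gives the convergence. Under the additional hypothesis, Lemma \ref{Lpress} holds with a fixed $k$ and $\|f_n\|_2\to0$, so that $|\Delta V|\le2k$. Finally, $\nabla(P_n+q)\to0$ in $L^2$ on compact subsets of $\{V>0\}$.
\end{proof}

\subsection{Steady states and profiles}

Consider nonzero $0\le V\in L^1\cap H^1$ with $\Delta V\in L^\infty$ such that $\Delta V+V^p+\frac b2|y|^2$ is locally constant on $\{V>0\}$. Such functions are $C^1$ and vanish at infinity. We call $V$ a \emph{steady state} if $b=0$, and a \emph{$b$-profile} if $b>0$ and $V$ has compact support. The $b$-profiles are the dilates of profiles.

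We will use the standard nondegeneracy property of the obstacle problem:
\begin{equation}\label{nondeg}
V(x)>0,\ \ \Delta V\ge\tfrac12\text{ in }\{V>0\}\cap B_\rho(x)\quad\Longrightarrow\quad\sup_{B_\rho(x)}V\ge\frac{\rho^2}{4N}.
\end{equation}
It follows from the maximum principle for $V-|\cdot-x|^2/(4N)$.

\begin{lemma}\label{Lsteady}
Let $V$ be a steady state or a $b$-profile. Then
\begin{equation}\label{virial}
(N+2)E(V)=-b\int|y|^2V ,
\end{equation}
and $M(V)\ge M_c$, with strict inequality if $b>0$. If $M(V)<2M_c$, then $\{V>0\}$ is connected. If moreover $b=0$, then the pressure is a positive constant on $\{V>0\}$, the support is compact, and
\begin{equation}\label{diam}
\|V\|_\infty(\diam\spt V)^N\le C_0M(V),\qquad C_0=C_0(N).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega$ be a component of $\{V>0\}$, and let $\theta$ be a cut-off function equal to one near the origin. By Lemma \ref{Lglaeser}, $|\nabla V|^2\le CV$. Thus $|W|\le C(1+|y|)V$, and Lemma \ref{Libp} applies to $\theta(y/L)W$ in $\Omega$. Letting $L\uparrow\infty$ and using \eqref{poho}, we obtain \eqref{virial} for $V1_\Omega$. By \eqref{GN}, every component therefore carries mass at least $M_c$, and more than $M_c$ if $b>0$. This proves the first assertions.

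Now let $b=0$ and $M(V)<2M_c$, and let $P_0$ be the value of the pressure. Multiplying by $V$ and using $E(V)=0$ gives $P_0M(V)=\frac1N\int|\nabla V|^2>0$. Since \eqref{diam} is invariant under dilations, we may assume that $P_0=1$. Then $\|V\|_{H^1}\le C$ and $|\Delta V|\le1+\|V\|_\infty^p$. As in the previous proof, \eqref{sup} gives $\|V\|_\infty\le C$, and so $|\nabla V|\le C$. If $V(x)>0$, then either $V^p>\frac12$ somewhere in $B_1(x)$, or \eqref{nondeg} applies with $\rho=1$. In both cases $\int_{B_2(x)}V\ge c$. As $\{V>0\}$ is connected and the mass is bounded, its diameter is bounded as well.
\end{proof}

\section{The monotonicity formula}\label{S5}

This section contains the proofs of Proposition \ref{Pscale} and Theorem \ref{Tmono}. The Morrey norm is useful because it is differentiable along the flow at almost every time, and because it places a nearly steady droplet inside the region where $\phi$ is exactly quadratic.

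\subsection{The length scale}

\begin{proof}[Proof of Proposition \ref{Pscale}]
After a dilation, $\|\nabla v\|_2=1$, so that $\|v\|_2\le C$. Let $m_L$ be the supremum of the mass of $v$ over balls of radius $L$. Given $\eps>0$, choose $\theta\in C_c^\infty(B_1)$ with $0\le\theta\le1$ and $\int\theta^2\le(1+\eps)\int\theta^{p+1}$. We apply \eqref{GN} to $\theta((\cdot-z)/L)v$ and integrate over $z$. The mixed term vanishes, and we obtain
\[
\frac12<\frac1{p+1}\int v^{p+1}\le\frac12\Big(\frac{m_L}{M_c}\Big)^{2/N}\big(1+\eps+C_\theta L^{-2}\big).
\]
Hence $m_L$ exceeds any given number below $M_c$ once $L$ is large, uniformly in $v$. In particular $\Phi(v)\ge c$. On the other hand, the expression in \eqref{Phi} is at most $Cr^{-\gamma}\min\{1,r^{N/2}\}$. So $\Phi(v)\sim1$, and maximizing radii satisfy $r\sim1$.
\end{proof}

\begin{lemma}\label{Lgamma}
If $\gamma=\gamma(N)$ is small enough, then every centered steady state $V$ with $M(V)<2M_c$ is supported in the open ball $B_{1/4}$.
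\end{lemma}

\begin{proof}
Write $m=M(V)$, $d=\diam\spt V$ and $\chi_0=\chi(0)\ge\frac12$. Choosing $z\in\spt V$ and $r=d/\eps$ in \eqref{Phi}, with $0<\eps\le1$, gives
\begin{equation}\label{lowPhi}
\int\chi V=\Phi(V)\ge(\eps/d)^\gamma\big(\chi_0-\tfrac12\eps^2\big)m .
\end{equation}
By \eqref{diam}, the left-hand side is at most $Cmd^{-N}$. Taking $\eps=\frac12$ shows that $d\le d_0$, with $d_0$ independent of $\gamma\le\frac14$.

Suppose that $d\ge\frac1{10}$. By \eqref{diam}, half of the mass lies outside a ball $B_{\rho_0}$ with $\rho_0=\rho_0(N)\le1$. Hence $\int\chi V\le(\chi_0-\frac14\rho_0^2)m$. For $\eps=\rho_0/2$ and small $\gamma$, this contradicts \eqref{lowPhi}. So $d<\frac1{10}$.

If $\spt V\not\subset B_{1/4}$, then $|y|\ge\frac3{20}$ on $\spt V$, and $\int\chi V\le(\chi_0-\frac9{800})m$. But the choice $r=1$, $z\in\spt V$ gives $\Phi(V)\ge(\chi_0-\frac4{800})m$, a contradiction.
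\end{proof}

From now on $\gamma$ is fixed. Let $v\in\A$ be centered, with $E(v)<0$ and $M(v)\le2M_c$. By Proposition \ref{Pscale}, we have $\ell(v)\sim1$, $\|\nabla v\|_2\sim1$ and $|E(v)|\sim\Nn(v)$. Differentiating \eqref{Phi} in $r$ gives
\begin{equation}\label{I}
I:=\int v\,Y\cdot y=\gamma\int\chi v\sim1 .
\end{equation}
We define the \emph{speed of collapse} of $v$ by
\begin{equation}\label{b}
b(v)=-\frac1I\int v\,\xi\cdot Y .
\end{equation}
By \eqref{stress} and the Cauchy--Schwarz inequality, $|b(v)|\le C\min\{1,\sqrt{D(v)}\}$.

\begin{lemma}\label{Lnear}
Let $M_1<2M_c$. Let $v_n\in\A$ be centered, with $M(v_n)\le M_1$, $E(v_n)<0$ and $D(v_n)\to0$. Then a subsequence converges uniformly on $\R^N$ to a steady state supported in $B_{1/4}$, and $E(v_n)\to0$.
\end{lemma}

\begin{proof}
Let $V$ be a limit given by Lemma \ref{Lcomp}. Then $\int\chi V=\lim\Phi(v_n)>0$, so $V$ is a steady state. It is centered, because each integral in \eqref{Phi} passes to the limit. By Lemma \ref{Lgamma}, it is supported in $B_{1/4}$.

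If the convergence were not uniform, we could find $|y_n|\to\infty$ with $v_n(y_n)\ge c$ along a subsequence. The translates $v_n(\cdot+y_n)$ would converge to a second steady state, and Lemma \ref{Lsteady} would give $M_1\ge2M_c$. So the convergence is uniform, and hence also holds in $L^{p+1}$. Therefore $\liminf E(v_n)\ge E(V)=0$.
\end{proof}

\subsection{Cutting along the pressure}

The following inequality is the core of the paper. It is an equality for the $b$-profiles supported in $B_1$, by \eqref{virial}.

\begin{prop}\label{Pkey}
Let $M_1<2M_c$. There is $e_0>0$ such that every centered $v\in\A$ with $M(v)\le M_1$ and $-e_0\le E(v)<0$ satisfies
\begin{equation}\label{key}
(N+2)\,b(v)\,|E(v)|\le D(v).
\end{equation}
\end{prop}

\begin{proof}
Suppose that \eqref{key} fails for a sequence $v_n$ with $E(v_n)\uparrow0$. Then $b_n=b(v_n)>0$. Since $b_n\le C\sqrt{D(v_n)}$, we have $D(v_n)\le CE(v_n)^2\to0$ and $b_n\to0$. By Lemma \ref{Lnear}, we may assume that $v_n$ converges uniformly to a steady state $V$ supported in $B_{1/4}$. Let $P_0>0$ be its pressure.

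We drop the index $n$, take it as large as needed, and allow constants to depend on $V$ but not on $n$. We introduce the modified pressure and the excess dissipation,
\[
\Pi=P+b\phi,\qquad\zeta=\nabla\Pi=\xi+bY,\qquad D'=\int v|\zeta|^2 .
\]
By \eqref{b} and $|Y|^2\le Y\cdot y$,
\begin{equation}\label{pyth}
D'=D(v)-2b^2I+b^2\int v|Y|^2\le D(v)-b^2I .
\end{equation}
Lemmas \ref{Lglaeser} and \ref{Lpress} provide a function $f$ with
\begin{equation}\label{grad}
|\nabla v|^2\le Cv(1+\M f),\qquad\|f\|_2^2\le CD' .
\end{equation}
The droplet is the region where $\Pi$ is close to $P_0$, and the film is the region where $\Pi$ is small. Steps 2 and 3 show that the two remaining sets
\[
Z_1=\Big\{v>0,\ \frac{P_0}3\le\Pi\le\frac{2P_0}3\Big\},\qquad Z_2=\Big\{v>0,\ \Pi\ge\frac{P_0}3,\ |y|\ge\frac12\Big\}
\]
contribute only $O(D')$.

\emph{Step 1: The bulk of the droplet.} Since $\{V>0\}$ is connected and $M(V)\ge M_c$, there is a connected smooth domain $U\Subset\{V>0\}$ such that
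\[
V^p\le P_0/40\ \text{ outside }U,\qquad\int_UV>M_1-M_c .
\]
For large $n$ we have $v\ge c$ in $U$, $v^p\le P_0/20$ outside $U$, and $0\le b\phi\le P_0/40$. By Poincar\'e's inequality, $\int_U|\Pi-\bar\Pi|^2\le CD'$, where $\bar\Pi$ is the mean of $\Pi$ over $U$. Also $\Pi\to P_0$ in the sense of distributions in $U$, so $\bar\Pi\to P_0$. Chebyshev's inequality gives
\begin{equation}\label{bulk}
\big|U\cap\{\Pi\le4P_0/5\}\big|\le CD' .
\end{equation}

\emph{Step 2: Intermediate pressures.} Let $\psi\in C_c^1((P_0/5,4P_0/5))$ be equal to one on $[P_0/3,2P_0/3]$. We apply Lemma \ref{Libp} to $F=\psi(\Pi)^2v\nabla v$. Since $v$ is bounded,
\[
\int\psi^2\big(v\Delta v+|\nabla v|^2\big)=-2\int\psi\psi'\,v\nabla v\cdot\zeta\le\frac12\int\psi^2|\nabla v|^2+CD' .
\]
Where $\psi\ne0$, the Laplacian $\Delta v=\Pi-v^p-b\phi$ is bounded, and outside $U$ it is at least $P_0/10$. The contribution of $U$ is controlled by \eqref{bulk}. Hence $\int_{Z_1}v+|\nabla v|^2\le CD'$. By \eqref{grad} and Young's inequality,
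\[
\frac{|\nabla v|^4}v\le C|\nabla v|^2+Cv(\M f)^2 .
\]
The maximal theorem now gives
\begin{equation}\label{Z1}
\int_{Z_1}v+|\nabla v|^2+\frac{|\nabla v|^4}v\le CD' .
\end{equation}

\emph{Step 3: High pressures away from the droplet.} On $\{|y|\ge\frac14\}$ consider the barrier $\sigma=\frac{P_0}{40}(\frac12-|y|)_+^2$, which satisfies $\Delta\sigma\le P_0/20$. For large $n$ we have $v<\sigma$ near $\partial B_{1/4}$. Define $u=(v-\sigma)_+$ outside $B_{1/4}$ and $u=0$ inside. Now let $\psi\in C^1$ vanish on $(-\infty,P_0/4]$ and equal one on $[P_0/3,\infty)$. Where $\psi(\Pi)u\ne0$,
\[
\Delta(v-\sigma)\ge\Pi-\frac{P_0}{20}-\frac{P_0}{40}-\frac{P_0}{20}\ge\frac\Pi2 .
\]
Lemma \ref{Libp} with $F=\psi(\Pi)^2u\nabla u$ and the bound $0\le u\le v$ yield
\[
\int\psi^2\Big(\frac12u\Pi+|\nabla u|^2\Big)\le-2\int\psi\psi'\,u\nabla u\cdot\zeta\le\frac12\int\psi^2|\nabla u|^2+CD' .
\]
Since $u=v$ for $|y|\ge\frac12$, we conclude that
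\begin{equation}\label{Z2}
\int_{Z_2}v\Pi+|\nabla v|^2\le CD' .
\end{equation}

\emph{Step 4: The energy of the droplet.} Let $\eta=\Theta(\Pi)\theta(y)$. Here $\Theta$ and $\theta$ are smooth with values in $[0,1]$, $\Theta=0$ below $P_0/3$, $\Theta=1$ above $2P_0/3$, $\theta=1$ in $B_{1/2}$, and $\spt\theta\subset B_1$. On $\{v>0\}$, the function $\eta$ takes only the values $0$ and $1$ outside $Z=Z_1\cup Z_2$, and
\[
|\nabla\eta|\le C\big(|\zeta|1_{Z_1}+1_{Z_2}\big).
\]
On $Z\cap B_1$ we have $\Pi\ge P_0/3$, and so $|W|\le C(v\Pi+|\nabla v|^2)$. By \eqref{Z1} and \eqref{Z2},
\[
\int|W||\nabla\eta|\le C\sqrt{D'}\Big(\int_{Z_1}v+\frac{|\nabla v|^4}v\Big)^{1/2}+CD'\le CD' .
\]
Moreover, $|W||\nabla v|/v$ is integrable over $B_1$ by \eqref{grad}. So we may apply Lemma \ref{Libp} to $F=\eta W$. Since $Y=y$ in $B_1$, the identity \eqref{poho} gives
\begin{equation}\label{drop}
(N+2)\int\eta\,e(v)\ge\int\eta\,v\,\xi\cdot Y-CD' .
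\end{equation}

\emph{Step 5: The energy of the film.} Let $w=(1-\eta)v$. By \eqref{Z1} and \eqref{Z2}, $\int v^2|\nabla\eta|^2\le CD'$. Thus $w\in H^1$, as one sees by replacing $v$ with $(v-\eps)_+$ and letting $\eps\downarrow0$. By \eqref{bulk} and the choice of $U$,
\[
M(w)\le M_1-\int_Uv+CD'<M_c
\]
for large $n$. Hence $E(w)\ge0$ by \eqref{GN}. Outside $Z$ we have $e(w)=(1-\eta)e(v)$ almost everywhere. On $Z$, both quantities are bounded by $C(v+|\nabla v|^2+v^2|\nabla\eta|^2)$. Therefore
\begin{equation}\label{film}
\int(1-\eta)\,e(v)\ge-CD' .
\end{equation}

\emph{Step 6: Conclusion.} Adding \eqref{drop} and $N+2$ times \eqref{film}, and using \eqref{b}, we find
\[
(N+2)|E(v)|\le bI+\int(1-\eta)\,v\,\xi\cdot Y+CD' .
\]
We multiply by $b>0$ and note that $b\,\xi\cdot Y=\zeta\cdot bY-|bY|^2\le\frac14|\zeta|^2$. For large $n$, \eqref{pyth} then gives
\[
(N+2)\,b\,|E(v)|\le b^2I+\Big(\frac14+Cb\Big)D'\le D(v).
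\]
This is \eqref{key}, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{Tmono}}

By \eqref{energy}, $E(h(t))\le E(h_0)<0$ for every $t$. Hence $\|\nabla h(t)\|_2$ is bounded above and below on compact time intervals. By Proposition \ref{Pscale}, the radii in \eqref{Phi} may then be restricted to a compact subset of $(0,\infty)$. By \eqref{weak} and \eqref{stress}, the functions
\[
g_{r,z}(t)=r^{-\gamma}\int\chi\Big(\frac{x-z}r\Big)h(t)
\]
are locally Lipschitz, uniformly in these $r$ and in $z$. So $\Phi(h(t))$ is locally Lipschitz.

Consider a time $t$ at which $\Phi(h)$ is differentiable, $h(t)\in\A$, and which is a Lebesgue point of $h$ as an $H^1$-valued function. Almost every time has these properties. Since $S(\,\cdot\,;X)$ is continuous on $H^1$, all $g_{r,z}$ are differentiable at $t$. Let $(r,z)$ be a maximizer at time $t$, and set $v=r^Nh(t,z+r\,\cdot)$. The nonnegative function $\Phi(h)-g_{r,z}$ vanishes at $t$, so both terms have the same derivative there. With \eqref{I} and \eqref{b}, this reads
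\begin{equation}\label{ell}
\frac d{dt}\log\ell(h(t))=-r^{-N-4}\,b(v).
\end{equation}
As $r\sim\ell$ and $|b|\le C$, the second statement follows.

On $\T$, the function $\log\Nn(h)=\log|E(h)|+(N+2)\log\ell(h)$ is the sum of a nondecreasing and a locally Lipschitz function. We have $E(h)=r^{-N-2}E(v)$ and $D(h)=r^{-2N-6}D(v)$. Thus \eqref{energy} and \eqref{ell} give, almost everywhere,
\[
\frac d{dt}\log\Nn(h(t))\ge r^{-N-4}\Big(\frac{D(v)}{|E(v)|}-(N+2)\,b(v)\Big).
\]
Since $|E(v)|\sim\Nn(h(t))$, Proposition \ref{Pkey} provides $\nu>0$ such that the right-hand side is nonnegative whenever $\Nn(h(t))\le\nu$. The singular part of the derivative of $\log\Nn(h)$ is nonnegative as well. This proves the first statement.

In particular, $|E(v)|\ge c(h_0)>0$ at almost every time. By Lemma \ref{Lnear}, $D(v)$ is then bounded below, which is the third statement.\qed

\section{Convergence in similarity variables}\label{S6}

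In this section we prove Theorem \ref{Tconv}. Following the strategy of Giga and Kohn \cite{GK} for the semilinear heat equation, we construct a Lyapunov functional in similarity variables. The truncation errors are removed by an iteration of Stampacchia type.

For $K\ge1$ let $\phi_K=K^2\phi(\cdot/K)$ and $Y_K=\nabla\phi_K$, and set
\[
\F(v)=E(v)-a\int\phi_Kv .
\]
By \eqref{energy} and \eqref{weak}, the function $v$ in \eqref{simvar} satisfies
\begin{equation}\label{lyap}
\F(v(\tau_2))+\int_{\tau_1}^{\tau_2}\D(v)\,d\tau\le\F(v(\tau_1))
\end{equation}
whenever $\tau_1<\tau_2$ correspond to times in $\T$, where
\[
\D(v)=D(v)+(N+2)aE(v)+a\int v\,\xi\cdot Y_K+a^2\int v\,Y_K\cdot y .
\]

\begin{prop}\label{Pdiss}
Let $\Lambda>0$ and $m_1<M_c$. There are $K_0$ and $c>0$ with the following property. If $K\ge K_0$ and $v\in\A$ satisfies
\begin{equation}\label{dissh}
\int|\nabla v|^2+\int_{|y|>K/4}v|Y_K|^2\le\Lambda,\qquad\int_{|y|>K/4}v\le m_1,
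\end{equation}
then
\[
\D(v)\ge c\int v|\xi+aY_K|^2+c\int_{|y|>K/2}|\nabla v|^2 .
\]
\end{prop}

\begin{proof}
We write $Y=Y_K$, $D'=\int v|\xi+aY|^2$, and
\[
G(s)=\int_{|y|>s}|\nabla v|^2+v|Y|^2 .
\]
Fix $K/4\le s<s+4\delta\le K/2$, and let $A=\{s+\delta<|y|<s+3\delta\}$. Let $X=\tilde\eta(|y|)y$, where $\tilde\eta$ decreases from $1$ at $s+\delta$ to $0$ at $s+2\delta$ and $|\tilde\eta^{(j)}|\le C\delta^{-j}$. With $\omega=N-\dv X\ge0$, the identity \eqref{stress} gives $(N+2)E(v)=\int v\xi\cdot X+\mathcal R$, where
\[
\mathcal R=\int\nabla v\cdot(\mathrm{Id}-DX)\nabla v+\omega\Big(\frac12|\nabla v|^2-\frac p{p+1}v^{p+1}\Big)-\frac12v^2\Delta\omega .
\]
Completing the square,
\[
\D(v)=\int v\Big|\xi+\frac a2(X+Y)\Big|^2+a^2\int v\Big(Y\cdot y-\frac14|X+Y|^2\Big)+a\mathcal R .
\]
The fields $X$ and $Y$ are nonnegative multiples of $y$ with $|X|\le|Y|\le|y|$. Hence $Y\cdot y-\frac14|X+Y|^2\ge\frac34|Y-X|^2$, and so
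\begin{equation}\label{square}
\D(v)\ge\frac12D'+\frac{a^2}2\int_{|y|>s+2\delta}v|Y|^2+a\mathcal R .
\end{equation}

We estimate $\mathcal R$. Its integrand vanishes for $|y|<s+\delta$ and equals $(N+2)e(v)$ for $|y|>s+2\delta$. In between, we have $\mathrm{Id}-DX\ge0$, $\omega\le CK/\delta$ and $|\Delta\omega|\le CK/\delta^3$. We apply \eqref{GN} to $v$ times a cut-off that rises from $0$ at $|y|=s+2\delta$ to $1$ at $|y|=s+3\delta$. This product has mass at most $m_1<M_c$, and we obtain
\begin{equation}\label{Rbound}
\mathcal R\ge c\int_{|y|>s+2\delta}|\nabla v|^2-C\Big(\frac K\delta\Big)^3\int_Av^{p+1}+K^{-2}v^2 .
\end{equation}

Cover $A$ by disjoint cubes of side $\delta/2$ contained in $\{s<|y|<s+4\delta\}$. The mass $\mu$ of $v$ in this annulus is at most $16K^{-2}G(s)$. Summing the Gagliardo--Nirenberg inequalities on the cubes gives
\[
\int_Av^{p+1}\le C\mu^{\frac2N}G(s)+C\delta^{-N-2}\mu^{p+1},\qquad\int_Av^2\le C\mu^{\frac4{N+2}}G(s)^{\frac N{N+2}}+C\delta^{-N}\mu^2 .
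\]
Let $\alpha=\frac2{N+2}$. Since $G(s)\le\Lambda$ and $N\le3$, the last integral in \eqref{Rbound} is at most $CK^{-1}(K/\delta)^5G(s)^{1+\alpha}$. Together with \eqref{square}, this proves
\begin{equation}\label{iter}
c\big(D'+G(s+4\delta)\big)\le\D(v)+CK^{-1}(K/\delta)^8G(s)^{1+\alpha},
\end{equation}
with $c$ and $C$ depending only on $N$, $\Lambda$ and $m_1$.

Now let $G_j=G(K/2-2^{-j}K/4)$ and $q=2^{-8/\alpha}$. If $K$ is large, then \eqref{iter} shows that
\[
G_j\le\Lambda q^j\quad\Longrightarrow\quad c(D'+G_{j+1})\le\D(v)+\frac c2\Lambda q^{j+1}.
\]
The premise holds for $j=0$. If it holds for all $j$, we let $j\uparrow\infty$. Otherwise we take the first $j$ with $G_{j+1}>\Lambda q^{j+1}$ and absorb the last term. In both cases $\D(v)\ge\frac c2(D'+G(K/2))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tconv}]
We use \eqref{tight} with one function $\varphi$ supported in an annulus and one supported in $B_{1/4}$. Since $M-M_*<M/2<M_c$, it follows that \eqref{dissh} holds with $m_1=M/2$ and with $\Lambda$ independent of $K$, provided that $K$ is large and $\tau\ge\tau_0(K)$. We fix such a $K\ge K_0$. As $\F(v(\tau))$ is bounded, \eqref{lyap} and Proposition \ref{Pdiss} give $\D\ge0$ and $\int_{\tau_0}^\infty\D\,d\tau<\infty$.

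Let $\tau_n\uparrow\infty$. We can choose $\tau_n'<\tau_n$, corresponding to times in $\T$, such that $\tau_n-\tau_n'\to0$, $v(\tau_n')\in\A$ and $\D(v(\tau_n'))\to0$. By Proposition \ref{Pdiss}, Lemma \ref{Lcomp} applies with $q=a\phi_K$, and $\nabla v(\tau_n')\to0$ in $L^2(\{|y|>K/2\})$. Along a subsequence, therefore, $\nabla v(\tau_n')\to\nabla V$ in $L^2(\R^N)$. The limit is supported in $\overline{B_{K/2}}$, where $\phi_K=\frac12|y|^2$. Letting the parameter in \eqref{tight} tend to infinity gives $M(V)=M_*$. Thus $V$ is a profile, and $M_*>M_c$ by Lemma \ref{Lsteady}. By \eqref{GN} applied to $|v(\tau_n')-V|$, we also have $E(v(\tau_n'))\to E(V)$.

It remains to pass from $\tau_n'$ to $\tau_n$. By \eqref{weak} and \eqref{stress}, $\tau\mapsto\int\varphi v(\tau)$ is Lipschitz for each $\varphi\in C_c^\infty$. Hence $w_n=v(\tau_n)-V$ tends to zero weakly in $H^1$ and, along a subsequence, almost everywhere. By \eqref{energy}, $\limsup E(v(\tau_n))\le E(V)$. The Brezis--Lieb lemma \cite{BL} gives
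\[
E(v(\tau_n))=E(V)+E(|w_n|)+o(1),\qquad\|w_n\|_1\to M-M_*<M_c .
\]
So $c\|\nabla w_n\|_2^2\le E(|w_n|)\le o(1)$ by \eqref{GN}.
\end{proof}

\section{Profiles near the critical mass}\label{S7}

We turn to Theorem \ref{Tprof}. It rests on the nondegeneracy of the linearized operator
\[
L=-\Delta-pQ^{p-1}\quad\text{on }H^1_0(B_R).
\]
Let $Q_1=NQ+y\cdot\nabla Q$. By \eqref{Q}, the functions $Q$, $Q_1$ and $\partial_iQ$ belong to $H^1_0(B_R)$, and
\begin{equation}\label{LQ}
LQ=-(p-1)Q^p-1,\qquad LQ_1=-(N+2),\qquad L\partial_iQ=0 .
\end{equation}
The radial part of the next proof follows an argument of Chang, Gustafson, Nakanishi and Tsai \cite{CGNT}.

\begin{lemma}\label{Lnondeg}
The operator $L$ has no radial kernel. If $\psi\in H^1_0(B_R)$ is orthogonal to $1$, $y_1,\dots,y_N$ and $|y|^2$, and $\langle L\psi,\psi\rangle\le0$, then $\psi=0$.
\end{lemma}

\begin{proof}
By \eqref{GN}, $Q$ minimizes $E$ among nonnegative functions of mass $M_c$. Its second variation shows that $\langle L\psi,\psi\rangle\ge0$ whenever $\int\psi=0$. If equality holds, then $L\psi$ is constant.

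Suppose that $\psi\ne0$ is radial with $L\psi=0$. Pairing with $Q_1$ and $Q$ in \eqref{LQ} gives $\int\psi=\int\psi Q^p=0$. If $\psi$ changed sign only at one radius $r_1$, then $\psi\,(Q^p-Q(r_1)^p)$ would have a sign, which is impossible. So $\psi$ has at least three nodal domains. A nontrivial combination $\tilde\psi$ of its restrictions to the first two has mean zero and satisfies $\langle L\tilde\psi,\tilde\psi\rangle=0$. Thus $L\tilde\psi$ is constant. As $\tilde\psi$ vanishes on the third domain, the constant is zero, and uniqueness for the radial equation gives $\tilde\psi=0$. This contradiction proves the first claim.

For spherical harmonics of degree one, $-Q'$ is a positive solution of the radial equation and hence the ground state. For higher degrees, the quadratic form is then strictly positive. So the kernel of $L$ is spanned by the $\partial_iQ$.

Now let $\psi$ be as in the second claim. Then $L\psi$ is constant, and by \eqref{LQ}, $\psi$ is a combination of $Q_1$ and the $\partial_iQ$. Since $\int y_i\partial_iQ=-M_c$ and $\int|y|^2Q_1=-2\int|y|^2Q$, the orthogonality conditions give $\psi=0$.
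\end{proof}

\begin{proof}[Proof of Theorem \ref{Tprof}]
\emph{Step 1: Convergence to $Q$.} Let $V_n$ be profiles with $M(V_n)\to M_c$. We claim that, along a subsequence, they have dilates $U_n$ which converge uniformly to $Q$, are supported in $B_{R+o(1)}$, and satisfy
\begin{equation}\label{moments}
\int yU_n=0,\qquad\int|y|^2U_n=\int|y|^2Q,
\end{equation}
as well as
\begin{equation}\label{obst}
-\Delta U_n-U_n^p+\pi_n=\pi_n1_{\{U_n=0\}},\qquad\pi_n=c_n-\frac{b_n}2|y|^2\to1\ \text{ locally uniformly.}
\end{equation}

We first choose dilates $U_n$ and points $z_n$ such that $U_n(\cdot+z_n)$ is centered. Each $U_n$ is a $b_n$-profile with connected positivity set, by Lemma \ref{Lsteady}. So the equation in \eqref{obst} holds for some constant $c_n$. By \eqref{virial} and \eqref{Nbound}, $b_n\int|y|^2U_n\to0$. Since $U_n$ is bounded in $L^2$ and has mass at least $c$ in $B_2(z_n)$, we have $\int|y|^2U_n\ge c(1+|z_n|^2)$. Hence
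\[
b_n(1+|z_n|^2)\to0,\qquad D(U_n)=b_n^2\int|y|^2U_n\to0 .
\]
By Lemma \ref{Lnear}, $U_n(\cdot+z_n)$ converges uniformly to a steady state. It has mass $M_c$ and zero energy, so it optimizes \eqref{GN}. After adjusting the dilations and the $z_n$, the limit is $Q$.

Passing to the limit in the equation in $B_R$ gives $c_n\to1$, so $\pi_n(\cdot+z_n)\to1$ locally uniformly. By \eqref{nondeg}, for every $\eps>0$ the function $U_n$ vanishes on $\partial B_{R+\eps}(z_n)$ for large $n$. By connectedness, it is supported in $\overline{B_{R+\eps}(z_n)}$. Taking $X$ constant on the support in \eqref{stress} gives $\int yU_n=0$, and so $z_n\to0$. A further dilation by a factor tending to one achieves \eqref{moments}.

\emph{Step 2: Uniqueness.} Suppose that $V_n\ne\tilde V_n$ are profiles of equal mass tending to $M_c$, and let $U_n$, $\tilde U_n$ be as in Step 1. Two dilates of one function cannot both be profiles unless they coincide, so $\psi_n=U_n-\tilde U_n\ne0$. By \eqref{moments}, $\psi_n$ is orthogonal to $1$, $y_i$ and $|y|^2$, and hence to $\pi_n-\tilde\pi_n$. We subtract the two equations \eqref{obst} and test with $\psi_n$:
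\[
\int|\nabla\psi_n|^2-\int(U_n^p-\tilde U_n^p)\psi_n=-\int_{\{U_n=0\}}\pi_n\tilde U_n-\int_{\{\tilde U_n=0\}}\tilde\pi_nU_n\le0 .
\]
Thus $\psi_n/\|\psi_n\|_2$ is bounded in $H^1$ and supported in $B_{R+o(1)}$. A subsequence converges in $L^2$ to some $\psi\in H^1_0(B_R)$ with $\|\psi\|_2=1$ and $\langle L\psi,\psi\rangle\le0$, which inherits the orthogonality conditions. This contradicts Lemma \ref{Lnondeg}.

\emph{Step 3: Existence.} Consider the radial problem
\[
U''+\frac{N-1}rU'+|U|^{p-1}U+\frac b2r^2=1,\qquad U(0)=\alpha,\quad U'(0)=0 .
\]
The map $(\alpha,\rho,b)\mapsto(U(\rho),U'(\rho))$ is $C^1$ and vanishes at $(Q(0),R,0)$. Its Jacobian determinant in $(\alpha,\rho)$ at this point is $\partial_\alpha U(R)\,Q''(R)$. Here $Q''(R)=1$, and $\partial_\alpha U(R)\ne0$ because $L$ has no radial kernel. By the implicit function theorem, for small $b\ge0$ there are solutions $U_b$ with $U_b(\rho_b)=U_b'(\rho_b)=0$ that depend continuously on $b$ in $C^2$.

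Integrating \eqref{Q} over $B_R$ shows that $Q(0)>1$, so $Q''(0)<0$. Since also $Q''(R)>0$ and $Q'<0$ on $(0,R)$, the function $U_b$ is strictly decreasing on $(0,\rho_b)$ for small $b$. Extended by zero, it is a $b$-profile for $b>0$. By Lemma \ref{Lsteady}, it has negative energy and mass greater than $M_c$, and the mass tends to $M_c$ as $b\downarrow0$.

The dilate of $U_b$ with factor $(b/a)^a$ is a profile, and its pressure at the origin determines $b$. By Step 2, the continuous map $b\mapsto M(U_b)$ is therefore injective for small $b$. So it is a homeomorphism onto an interval with left endpoint $M_c$, and the theorem follows.
\end{proof}

\section{Construction of solutions}\label{S8}

In this last section we prove Theorem \ref{Texist}. We use the minimizing movement scheme and the flow interchange of Matthes, McCann and Savar\'e \cite{MMS}, which were applied to \eqref{tfe} with subcritical mass in \cite{CEFF}. Two additions are needed: a truncation, because $E$ is not bounded below, and the energy inequality with the full dissipation.

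\begin{proof}[Proof of Theorem \ref{Texist}]
It suffices to construct a solution with finite second moment on an interval $[0,T_0]$ whose length depends only on bounds for $M(h_0)$ and $\|\nabla h_0\|_2$. Indeed, we can then restart repeatedly, each time at a point of $\T$ in the second half of the interval. If the restarting times have a finite limit, the gradient is unbounded.

\emph{Step 1: The scheme.} Let $B(v)=\frac1{p+1}\int v^{p+1}$. Choose a smooth function $\Gamma\le B(h_0)+2$ with $0\le\Gamma'\le1$ and $\Gamma(s)=s$ for $s\le B(h_0)+1$, and set
\[
E^\sharp(v)=\frac12\int|\nabla v|^2-\Gamma(B(v)).
\]
This functional is bounded below, and its sublevels in the set of densities of mass $M(h_0)$ are bounded in $H^1$. Let $W_2$ be the Wasserstein distance. By the direct method, $E^\sharp+\frac1{2s}W_2^2(\cdot,v_0)$ has a minimizer $v$ for every $s>0$ and every density $v_0$ of this mass with finite second moment.

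Fix a step $\delta>0$ and define $h^k$ recursively as such a minimizer, with $s=\delta$, $v_0=h^{k-1}$ and $h^0=h_0$. For $t\in((k-1)\delta,k\delta]$ set $h^\delta(t)=h^k$. Let $\tilde h^\delta(t)$ be De Giorgi's interpolant, that is, a minimizer with $v_0=h^{k-1}$ and $s=t-(k-1)\delta$. Both interpolants are bounded in $H^1$, and the usual estimates give
\[
W_2(h^\delta(t),h^\delta(t'))\le C\sqrt{|t-t'|+\delta},\qquad W_2(h^\delta(t),\tilde h^\delta(t))\le C\sqrt\delta .
\]
For densities in a bounded subset of $H^1$, mollification shows that
\[
\|u-v\|_2\le C\eps+C\eps^{-1-N/2}W_2(u,v)\quad\text{for all }\eps>0.
\]
So $B$ is uniformly continuous with respect to $W_2$ on such sets. Hence there is $T_0$, with the required dependence, such that the truncation is inactive for both interpolants on $[0,T_0]$ when $\delta$ is small. Along a subsequence, both converge for every $t$, strongly in $L^1\cap L^{p+1}$ and weakly in $H^1$, to a weakly continuous curve $h$ with finite second moment.

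\emph{Step 2: Properties of minimizers.} Let $v$ be one of these minimizers, and let $\mathbf t$ be the optimal map from $v$ to $v_0$. Variation along the flow of a vector field $X$ gives
\begin{equation}\label{EL}
S(v;X)=\frac1s\int v\,(x-\mathbf t(x))\cdot X .
\end{equation}
Along the heat flow $u$ starting from $v$, we have
\[
-\frac d{dt}E^\sharp(u)\ge\|\Delta u\|_2^2-\|u^p\|_2\|\Delta u\|_2\ge\frac12\|\Delta u\|_2^2-C,
\]
because $H^1\subset L^{2p}$. The flow interchange estimate \cite[Theorem 3.2]{MMS} therefore gives $v\in H^2$ and
\[
\frac s2\|\Delta v\|_2^2\le\int v_0\log v_0-\int v\log v+Cs .
\]
By \eqref{converse} and \eqref{EL}, it follows that $v\in\A$ and $D(v)\le W_2^2(v,v_0)/s^2$.

The entropy is bounded in terms of the second moment and the $L^2$ norm. Summing over $k$ shows that $h^\delta$ is bounded in $L^2((0,T_0);H^2)$. Hence $h(t)\in H^2$ for almost every $t$, and $h^\delta\to h$ strongly in $L^2((0,T_0);H^1)$. After passing to a subsequence, the convergence is strong in $H^1$ for almost every $t$. By \eqref{EL},
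\[
\int\varphi\,(h^k-h^{k-1})=\delta\,S(h^k;\nabla\varphi)+O\big(W_2^2(h^k,h^{k-1})\big),
\]
and the errors sum to $O(\delta)$. In the limit we obtain \eqref{weak}, with $S(h;\nabla\varphi)$ as the inner integral.

\emph{Step 3: The energy inequality.} De Giorgi's identity \cite[Lemma 3.2.2]{AGS} and the bound on $D(v)$ from Step 2 give, for grid points $t_1<t_2$,
\begin{equation}\label{DG}
E(h^\delta(t_2))+\frac12\int_{t_1}^{t_2}D(h^\delta)+D(\tilde h^\delta)\,dt\le E(h^\delta(t_1)).
\end{equation}
Fix $t$ such that $h(t)\in H^2$ and $\Lambda=\liminf D(h^\delta(t))$ is finite. Along a subsequence that realizes $\Lambda$, Lemma \ref{Lcomp} gives convergence in $H^1_\loc$ and locally uniformly. So $S(h(t);X)^2\le\Lambda\int h(t)|X|^2$ for all $X$. By \eqref{converse}, $h(t)\in\A$ and $D(h(t))\le\Lambda$. The same argument applies to $\tilde h^\delta$.

By Fatou's lemma, $h(t)\in\A$ for almost every $t$, so \eqref{weak} holds by \eqref{stress}. Moreover, \eqref{DG} yields \eqref{energy} for $s=0$ and for every $s$ at which $h^\delta(s)$ converges strongly in $H^1$.
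\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{BH} J. G. Berryman and C. J. Holland, Stability of the separable solution for fast diffusion, \emph{Arch. Rational Mech. Anal.} 74 (1980), 379--388.

\bibitem{BP98} A. L. Bertozzi and M. C. Pugh, Long-wave instabilities and saturation in thin film equations, \emph{Comm. Pure Appl. Math.} 51 (1998), 625--661.

\bibitem{BP00} A. L. Bertozzi and M. C. Pugh, Finite-time blow-up of solutions of some long-wave unstable thin film equations, \emph{Indiana Univ. Math. J.} 49 (2000), 1323--1366.

\bibitem{Bian} S. Bian, Steady states and dynamics of a higher dimensional thin film equation, arXiv:2602.18827.

\bibitem{BL} H. Brezis and E. Lieb, A relation between pointwise convergence of functions and convergence of functionals, \emph{Proc. Amer. Math. Soc.} 88 (1983), 486--490.

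\bibitem{BZ} J. E. Brothers and W. P. Ziemer, Minimal rearrangements of Sobolev functions, \emph{J. Reine Angew. Math.} 384 (1988), 153--179.

\bibitem{CEFF} J. A. Carrillo, A. Esposito, C. Falc\'o and A. Fern\'andez-Jim\'enez, Competing effects in fourth-order aggregation-diffusion equations, \emph{Proc. Lond. Math. Soc.} 129 (2024); arXiv:2307.14706.

\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi and T.-P. Tsai, Spectra of linearized operators for NLS solitary waves, \emph{SIAM J. Math. Anal.} 39 (2007/08), 1070--1111.

\bibitem{EGK} J. D. Evans, V. A. Galaktionov and J. R. King, Blow-up similarity solutions of the fourth-order unstable thin film equation, \emph{European J. Appl. Math.} 18 (2007), 195--231.

\bibitem{GGU} L. Giacomelli, G. Gr\"un and J. Utley, Integral inequalities for the thin-film equation in multiple space dimension: improvements and applications, preprint, 2026, cvgmt.sns.it/paper/7847.

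\bibitem{GK} Y. Giga and R. V. Kohn, Asymptotically self-similar blow-up of semilinear heat equations, \emph{Comm. Pure Appl. Math.} 38 (1985), 297--319.

\bibitem{GI} M. V. Gnann and S. Ibrahim, Well-posedness and stability of the self-similar profile for a thin-film equation with gravity, arXiv:2602.16549.

\bibitem{LN} Y. Y. Li and L. Nirenberg, Generalization of a well-known inequality, in \emph{Contributions to Nonlinear Analysis}, Birkh\"auser, 2006, 365--370.

\bibitem{LV} P.-L. Lions and C. Villani, R\'egularit\'e optimale de racines carr\'ees, \emph{C. R. Acad. Sci. Paris S\'er. I} 321 (1995), 1537--1541.

\bibitem{LW} J.-G. Liu and J. Wang, A generalized Sz.~Nagy inequality in higher dimensions and the critical thin film equation, \emph{Nonlinearity} 30 (2017), 35--60.

\bibitem{MMS} D. Matthes, R. J. McCann and G. Savar\'e, A family of nonlinear fourth order equations of gradient flow type, \emph{Comm. Partial Differential Equations} 34 (2009), 1352--1397.

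\bibitem{MR} F. Merle and P. Rapha\"el, On universality of blow-up profile for $L^2$ critical nonlinear Schr\"odinger equation, \emph{Invent. Math.} 156 (2004), 565--672.

\bibitem{Seis} C. Seis, The thin-film equation close to self-similarity, \emph{Anal. PDE} 11 (2018), 1303--1342.

\bibitem{SW} C. Seis and D. Winkler, Invariant manifolds for the thin film equation, \emph{Arch. Ration. Mech. Anal.} 248 (2024); arXiv:2212.02262.

\bibitem{Slepcev} D. Slep\v cev, Linear stability of selfsimilar solutions of unstable thin-film equations, \emph{Interfaces Free Bound.} 11 (2009), 375--398.

\bibitem{SP} D. Slep\v cev and M. C. Pugh, Selfsimilar blowup of unstable thin-film equations, \emph{Indiana Univ. Math. J.} 54 (2005), 1697--1738.

\bibitem{WBB} T. P. Witelski, A. J. Bernoff and A. L. Bertozzi, Blowup and dissipation in a critical-case unstable thin film equation, \emph{European J. Appl. Math.} 15 (2004), 223--256.

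\end{thebibliography}

\end{document}
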